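\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remarks}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}

\newcommand{\U}{{\mathcal U}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\si}{\sigma}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\dcfa}{{\rm DCF}_m{\rm A}}
\newcommand{\dcf}{{\rm DCF}_m}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ind}{\mathrel{\raise.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-.9ex\hbox{$\smile$}}}}}

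\begin{document}
\title{Canonical bases and the Zilber dichotomy in partial differential fields with an automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study types of arbitrary rank in existentially closed fields of characteristic $0$ with several derivations and an automorphism, all commuting. We show that their canonical bases are analysable in definable fields, up to sets of smaller dimension. It follows that Zilber's dichotomy holds for all regular types: each is locally modular, or is non-orthogonal to a field of constants or to the intersection of such a field with a fixed field. We give applications to definable groups and to lattice equations.
\end{abstract}

\section{Introduction}

The algebraic study of differential and difference equations goes back to Ritt, Kolchin and Cohn. Model theory enters the subject through existentially closed fields, which serve as universal domains. For $m$ commuting derivations in characteristic $0$ these are the models of $\dcf$, and for one automorphism the models of ACFA. Le\'on S\'anchez \cite{LS1} showed that the two can be combined: fields with $m$ derivations and an automorphism, all commuting, have a model companion $\dcfa$. This theory is supersimple and unstable. Its definable sets are built from regular types, so to understand how they interact one must know which geometries a regular type can carry.

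Our starting point is the work of Bustamante Medina, Chatzidakis and Montenegro \cite{BCM}. They show that a Zariski dense definable subgroup of a simple algebraic group is governed by a field of constants, or by its intersection with a fixed field. Zilber's principle predicts much more: these fields should account for every failure of linearity, whether or not a group is present. Without derivations this was proved by Chatzidakis and Hrushovski \cite{CH}:

\medskip\noindent
{\bf Theorem}. {\em In a model of {\rm ACFA} of characteristic $0$, a type of SU-rank $1$ is one-based or is non-orthogonal to the fixed field.}

\medskip\noindent
With several operators there are also regular types of intermediate dimension, whose realisations depend on arbitrary functions of fewer variables. The main result about them is due to Moosa, Pillay and Scanlon \cite{MPS}:

\medskip\noindent
{\bf Theorem}. {\em In $\dcf$, a regular type which is not locally modular is non-orthogonal to a regular generic type of a definable subgroup of the additive group.}

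\medskip\noindent
They left open the passage from the group to a field. Such groups need not be related to fields, as S\"uer's analysis of the heat equation shows \cite{Su}. In $\dcfa$ the dichotomy is known for finite-dimensional types (\cite{Bu1}, \cite{LS1}), by the jet space method of Pillay and Ziegler \cite{PZ}. Bustamante Medina \cite{Bu2} adapted the method of \cite{MPS} and obtained it for types of SU-rank $1$; see \cite{LS2} for $\dcf$. These results do not give the dichotomy in infinite rank. The automorphism creates many types of infinite rank which neither reduct can see. For instance, a generic solution of $\si(y)=\delta(y)$ is both differentially and transformally transcendental.

We prove the dichotomy with no restriction on rank or dimension. If $\Lambda$ is a space of linear combinations of the derivations, closed under the Lie bracket, let $C_\Lambda$ be its field of constants.

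\medskip\noindent
{\bf Theorem \ref{dichotomy}}. {\em A regular type of $\dcfa$ is locally modular, or is non-orthogonal to a generic type of a field $C_\Lambda$, or of a field $C_\Lambda\cap\fix(\si^\ell)$ with $\si^\ell\Lambda\si^{-\ell}=\Lambda$.}

\medskip\noindent
This comes from a result about arbitrary types. The transcendence degree of $K(\si^i\delta^\alpha a:|i|+|\alpha|\le r)$ over $K$ is eventually a polynomial in $r$, and we call its degree $\deg(a/K)$. Let $\F_d$ be the family of the above fields which have degree $d$.

\medskip\noindent
{\bf Theorem \ref{main}}. {\em Let $K\subseteq B$ be algebraically closed difference-differential fields, and $\deg(a/K)\le d$. Assume that every element of $\acl(Ba)$ of degree $<d$ over $B$ lies in $B$. Then $\Cb(a/B)$ is analysable over $Ka$ in $\F_d$ and the types of degree $<d$.}

\medskip\noindent
We deduce that non-commutativity of definable groups forces the presence of a field, even for solvable groups (Corollary \ref{groups}). We also obtain a linear test for local modularity (Corollary \ref{test}). It applies to every scalar lattice equation $\delta y=F(\si^{-r}y,\ldots,\si^sy)$ in which a shift occurs.

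The idea of linearising a family of subvarieties at a generic point is taken from \cite{PZ} and \cite{MPS}. Instead of jets or arcs we use the classical integrability tensor of a double fibration. This is a bilinear map between solution spaces of linear equations, and the heart of the paper is to extract a field from it (Theorem \ref{bilinear}). The elements of the field arise from the characteristic polynomial of a matrix of pseudo-differential operators. That polynomial is related to the determinant of Sato and Kashiwara \cite{SK}, and our trace computation is modelled on Gabber's \cite{Ga}. Critical modules correspond to the almost simple groups of Cassidy and Singer \cite{CS}. Working modulo a family of negligible types follows Wagner \cite{W2} and Palac\'{\i}n and Wagner \cite{PW}.

\medskip\noindent
Section 2 collects what we need from algebra and model theory. Section 3 proves the bilinear result, and Section 4 the theorem on canonical bases. Section 5 contains the dichotomy and the applications.

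\section{Preliminaries}

{\bf Notation and conventions:} All fields have characteristic $0$. We fix a sufficiently saturated and homogeneous model $(\U,\Delta,\si)$ of $\dcfa$, with $\Delta=\{\delta_1,\ldots,\delta_m\}$. Tuples are finite, and parameter sets are small unless we say otherwise. The letter $K$ denotes an algebraically closed difference-differential subfield, and $K\langle a\rangle$ the field generated over it by all $\si^i\delta^\alpha a$, $i\in\mathbb Z$. Unmarked tensor products are over $\U$.

\subsection{Difference-differential modules}

Let $D_0=\U[\Delta]$ be the ring of linear differential operators, and $D=D_0[\si,\si^{-1}]$, with $\si f=\si(f)\si$. Both are left Noetherian. Let $R$ be one of them, and let $R_{\le r}$ be the $\U$-span of the monomials $\si^i\delta^\alpha\in R$ with $|i|+|\alpha|\le r$.

\begin{fact} (See \cite{KLMP}.)
Let $X$ be an $R$-module generated by a finite-dimensional subspace $X_0$. Then $\dim R_{\le r}X_0$ is a polynomial in $r$ for large $r$. Its degree $\deg X$ does not depend on $X_0$; we put $\deg 0=-1$. If $\deg X\le d$, then $d!$ times the coefficient of $r^d$ is an integer $\mu_d(X)\geq 0$, also independent of $X_0$. Submodules, quotients and extensions of modules of degree $\le d$ have degree $\le d$, and $\mu_d$ is additive on exact sequences of such modules.
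\end{fact}

We write $\deg_0$ for the degree over $D_0$. Modules are over $D$ unless we say otherwise.

\begin{defn}
A non-zero $R$-module is {\em pure of degree $d$} if all its non-zero finitely generated submodules have degree $d$. It is {\em critical} if it is finitely generated and all its proper quotients have smaller degree.
\end{defn}

\begin{rem}\label{modules} Items (a) to (c) follow from additivity and Noetherianity.
\begin{enumerate}
\item[(a)] A critical module is pure, and its non-zero submodules are critical. A non-zero homomorphism from a critical module to a pure module of the same degree is injective.
\item[(b)] A non-zero finitely generated module has a critical quotient of the same degree. If it is pure of degree $d$, it has a cyclic critical submodule (minimise $\mu_d$).
\item[(c)] If $\deg X\le d$, then $X$ has a largest submodule of degree $<d$, and the quotient is zero or pure of degree $d$. So $X$ has a finite chain of submodules whose factors are critical of degree $d$ or have degree $<d$.
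\item[(d)] The derivations act on $X\otimes Y$ by the Leibniz rule, and $\si$ acts diagonally. If $w=\sum_{i=1}^n x_i\otimes y_i$ with $n$ minimal, we call the $x_i$ the {\em left coefficients} of $w$ and the $y_i$ its {\em right coefficients}. If the left coefficients generate $X$, then $w$ has non-zero image in $X'\otimes Y$ for each non-zero quotient $X'$ of $X$. The same holds on the right.
\item[(e)] For the order filtration, $\gr D_0$ is a polynomial ring in $m$ variables over $\U$. The {\em characteristic variety} $\Ch(X)\subseteq\U^m$ of a finitely generated $D_0$-module is the support of $\gr X$ for any good filtration. It is a cone of dimension $d=\deg_0X$, with at most $\mu_d(X)$ components of that dimension. The variety of an extension is the union of the varieties of the two factors. Finally, $\Ch(D_0x)$ is the zero set of the symbols of the operators killing $x$.
\end{enumerate}
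\end{rem}

\begin{lem}\label{twocases}
Let $X$ be a pure $D$-module of degree $d$ and $0\ne x\in X$. Then $\deg_0D_0x\in\{d-1,d\}$. If $X$ is critical, this number does not depend on $x$.
\end{lem}

\begin{proof}
The first assertion follows from $\deg_0D_0x\le\deg Dx\le\deg_0D_0x+1$. The elements $x$ with $\deg_0D_0x<d$ form a $D$-submodule $X'$. If $X$ is critical and $X'\ne0$, then $\deg X/X'<d$. For any $x\in X$, both $D_0x\cap X'$ and the image of $D_0x$ in $X/X'$ then have $\deg_0<d$. So $X'=X$.
\end{proof}

\subsection{Model theory of difference-differential fields}

\begin{fact} (\cite{LS1})
The completions of $\dcfa$ are supersimple and eliminate imaginaries. The set $\acl(A)$ is the field-theoretic algebraic closure of the difference-differential field generated by $A$. We have $a\ind_Ab$ if and only if $\acl(Aa)$ and $\acl(Ab)$ are algebraically independent over $\acl(A)$. Every small difference-differential field extending $K$ embeds in $\U$ over $K$.
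\end{fact}

\begin{para}{\bf Differentials}.
Let $\Omega_{\U/A}$ be the space of K\"ahler differentials of $\U$ over $\acl(A)$. It is a $D$-module, and the exterior derivative $\dd$ commutes with $\Delta$ and $\si$. Let $\Omega(a/A)$ be the submodule generated by the entries of $\dd a$. Elements are algebraically independent exactly when their differentials are linearly independent. Hence:
\begin{itemize}
\item $\deg(a/A)=\deg\Omega(a/A)$, and $c\in\acl(Aa)$ if and only if $\dd c\in\Omega(a/A)$;
\item $\Omega(a/Ab)=\Omega(a/A)/(\Omega(a/A)\cap\Omega(b/A))$;
\item $a\ind_Ab$ if and only if $\Omega(a/A)\cap\Omega(b/A)=0$.
\end{itemize}
\end{para}

\begin{para}{\bf Solutions}.
A finitely generated module $X$ is finitely presented, so it is {\em defined over} some $K$, that is, $X=\U\otimes_KX_K$. Put $\Sol(X)={\rm Hom}_D(X,\U)$. Identifying a solution with its values on generators of $X_K$, we view $\Sol(X)$ as a $K$-definable subgroup of some $\U^n$. For $u\in\Sol(X)$, the map $x\mapsto\dd(u(x))$ on $X_K$ induces a surjection $X\to\Omega(u/K)$. We call $u$ {\em generic over $K$} if this is an isomorphism.
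\end{para}

\begin{lem}\label{sol} Let $X$ be a finitely generated module, defined over $K$.
\begin{enumerate}
\item There are generic solutions over $K$. The solutions separate the points of $X$.
\item Every solution of a submodule extends to $X$.
\item Let $Y$ be an $R$-module. Each non-zero element of $X\otimes Y$ has non-zero image under one of the $R$-linear maps $u\otimes1:X\otimes Y\to Y$, $u\in\Sol(X)$. In particular, if $Y$ is pure of degree $d$, then $X\otimes Y$ has no non-zero $R$-submodule of degree $<d$.
\end{enumerate}
\end{lem}

\begin{proof}
The symmetric algebra of $X_K$ is a polynomial ring on which $\Delta$ and $\si$ act. Its fraction field embeds in $\U$ over $K$, and this gives a generic solution. It vanishes on no non-zero element of $X_K$, and $K$ can be enlarged. This proves (1), and (3) follows. For (2), let $u'$ be a solution of $X'\subseteq X$, with both defined over $K$. Argue in the same way with the quotient of the symmetric algebra by the elements $x-u'(x)$, $x\in X'_K$, which is again a polynomial ring.
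\end{proof}

\subsection{Definable fields}\label{fields}

Let $\Lambda$ be a subspace of codimension $e$ of the $\U$-span $\U\Delta$ of $\Delta$, closed under the Lie bracket. After renumbering $\Delta$, it has a unique basis of the form
\begin{equation}\label{basis}
\lambda_j=\delta_j-\sum_{i\le e}f_{ji}\delta_i\qquad(e<j\le m).
\end{equation}
The $\lambda_j$ commute, since their brackets lie both in $\Lambda$ and in the span of $\delta_1,\ldots,\delta_e$. If $\si^\ell\Lambda\si^{-\ell}=\Lambda$, then they commute with $\si^\ell$, by uniqueness. We write $\Lambda^\perp\subseteq\U^m$ for the zero set of the symbols of $\Lambda$.

\begin{defn}
Let $C_\Lambda=\{x\in\U:\lambda x=0\text{ for all }\lambda\in\Lambda\}$ and $M(C_\Lambda)=D/D\Lambda$. If $\si^\ell\Lambda\si^{-\ell}=\Lambda$ for some $\ell\ge1$, take the least such $\ell$ and put
\[F_\Lambda=C_\Lambda\cap\fix(\si^\ell),\qquad M(F_\Lambda)=D/(D\Lambda+D(\si^\ell-1)).\]
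The family $\F_d$ consists of the fields $C_\Lambda$ with $e=d-1$ and the fields $F_\Lambda$ with $e=d$. For each of these fields, $\Sol(M(k))=k$.
\end{defn}

\begin{lem}\label{fieldcritical}
If $k\in\F_d$, then $M(k)$ is critical of degree $d$.
\end{lem}

\begin{proof}
The $D_0$-module $S=D_0/D_0\Lambda$ has as a basis the monomials in $\delta_1,\ldots,\delta_e$, and $\gr S$ is the coordinate ring of $\Lambda^\perp$. As this is a domain, $\dim (D_0)_{\le r}v\ge\binom{r+e}{e}$ for every non-zero $v\in S$.

We have $M(C_\Lambda)=\bigoplus_{i\in\mathbb Z}\si^iS$, with dimension polynomial $\sum_{|i|\le r}\binom{r-|i|+e}{e}$ of degree $e+1$. If $v\neq 0$, then looking at its non-zero component of largest index shows that $\dim D_{\le r}v$ is at least this sum. So $\mu_d(M(C_\Lambda)/Dv)=0$.

Similarly $M(F_\Lambda)=\bigoplus_{0\le i<\ell}\si^iS$ has degree $e$ and $\mu_e=\ell$. The characteristic variety of a non-zero $D$-submodule contains one of the $\ell$ distinct spaces $\si^i(\Lambda^\perp)$, and hence all of them. So the submodule also has $\mu_e=\ell$.
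\end{proof}

Thus if $k\in\F_d$ is defined over $K$, an element of $k$ is generic over $K$ or has degree $<d$ over $K$.

\subsection{Canonical bases and foreign types}

Let $B$ be an algebraically closed difference-differential subfield, possibly large. We write $\Cb(a/B)$ for the smallest difference-differential subfield $B_0\subseteq B$ such that $B_0\langle a\rangle$ and $B$ are linearly disjoint over $B_0$. It is finitely generated (\cite{BCM}, \S2.4) and is interalgebraic with the usual canonical base. In particular it is algebraic over any Morley sequence in $\tp(a/\acl(B_0))$.

\begin{defn}
\begin{enumerate}
\item The type $\tp(b/A)$ is {\em foreign} to a family of definable sets if $b\ind_Bx$ whenever $B\supseteq A$, $b\ind_AB$, and $x$ lies in a member of the family defined over $B$. It is {\em foreign to degree $<d$} if the same holds for all $x$ with $\deg(x/B)<d$.
\item The type $\tp(c/A)$ is {\em almost internal to $\F_d$} if there is $B\supseteq A$ with $c\ind_AB$, such that $c$ is algebraic over $B$ and finitely many elements of $B$-definable fields from $\F_d$.
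\item The type $\tp(b/A)$ is {\em analysable in $\F_d$ and the types of degree $<d$} if $b\in\acl(Ac_1\ldots c_r)$ for some $c_i\in\acl(Ab)$, where each $\tp(c_i/Ac_1\ldots c_{i-1})$ has degree $<d$ or is almost internal to $\F_d$.
\end{enumerate}
\end{defn}

Foreignness passes to non-forking extensions, and to types over $A$ of tuples from $\acl(Ab)$. The next lemma is standard (\cite{W1}, \S3.4).

\begin{lem}\label{notforeign}
If $\tp(b/A)$ is not foreign to degree $<d$ (resp.\ to $\F_d$), then there is $c\in\acl(Ab)\setminus\acl(A)$ whose type over $A$ has degree $<d$ (resp.\ is almost internal to $\F_d$).
\end{lem}

\begin{proof}
Let $y\ind_Ab$, and let $x$ witness the failure of foreignness over $Ay$. Take $c\in\Cb(yx/\acl(Ab))$ outside $\acl(A)$. It is algebraic over a Morley sequence $(y_ix_i)$ in $\tp(yx/\acl(Ab))$, and the sequence $(y_i)$ is independent from $c$ over $A$.
\end{proof}

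\section{The bilinear result}

A homomorphism $N\to W\otimes M$ gives a bilinear map $\Sol(W)\times\Sol(M)\to\Sol(N)$. The basic example is multiplication in a field of $\F_d$. We show that a field is present whenever the three degrees are equal. Two lemmas are needed. The first will provide the space $\Lambda$, and the second the elements of the field.

\begin{lem}\label{sum}
Let $S$ and $M$ be finitely generated $D_0$-modules, with $S$ critical. Let $0\ne w\in S\otimes M$, and assume that its right coefficients generate $M$. If $V_1$ is a component of $\Ch(S)$ of maximal dimension, and $V_2$ is any component of $\Ch(M)$, then $V_1+V_2\subseteq\Ch(D_0w)$.
\end{lem}

\begin{proof}
Let $X$ be a finitely generated $D_0$-module, and $\mathfrak p$ the ideal of a component of $\Ch(X)$. Call an element of a graded $\gr D_0$-module {\em torsion} if it is killed by a homogeneous element outside $\mathfrak p$.

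\medskip\noindent
{\bf Claim}. $X$ has an exhaustive $\mathbb Z$-filtration, compatible with the order filtration, whose graded module is non-zero and torsion-free.

\smallskip
Given a compatible filtration $F$, let $F'_n$ consist of those $x\in F_{n+1}$ whose class in $\gr^F_{n+1}X$ is torsion. Then $F'$ is compatible, $F_n\subseteq F'_n$, and the kernel of $\gr^FX\to\gr^{F'}X$ is exactly the torsion. Start from a good filtration, iterate, and take the union. The resulting graded module is the direct limit of the previous ones, so it is torsion-free. It is non-zero because the first one is not entirely torsion. This proves the claim.

\medskip
All associated primes of this graded module are contained in $\mathfrak p$. The intersection $X^\infty$ of the steps of the filtration is a proper submodule. If $x\notin X^\infty$, then the symbol of any operator sending $x$ into $X^\infty$ kills the symbol of $x$, and so lies in $\mathfrak p$. Hence $\Ch(X/X^\infty)$ contains the chosen component.

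Apply this to $(S,V_1)$ and $(M,V_2)$. As $S$ is critical, $S^\infty=0$. The image of $w$ in $S\otimes(M/M^\infty)$ is non-zero. Both filtrations are now separated, so this image has a non-zero leading term $\bar w\in\gr S\otimes\gr M$. If an operator with symbol $f$ kills $w$, then by the Leibniz rule $f(\xi+\eta)$ kills $\bar w$, where $\xi$ and $\eta$ act on the two factors. So $f(\xi+\eta)$ lies in an associated prime of $\gr S\otimes\gr M$. Since $\U$ is algebraically closed, such a prime is generated by an associated prime of each factor. It is therefore contained in the ideal of $V_1\times V_2$, and $f$ vanishes on $V_1+V_2$.
\end{proof}

\begin{para}\label{norms}{\bf Norms}.
Let $L$ be a field with finitely many pairwise commuting derivations $\partial_1,\ldots,\partial_e$ and $\lambda_j$. Let $Q$ be the skew field of fractions of $L[\partial_1,\ldots,\partial_e]$. The order and the principal symbol extend multiplicatively to $Q^\times$, with values in $\mathbb Z$ and in $L(\xi)=L(\xi_1,\ldots,\xi_e)$. We have
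\begin{equation}\label{comm}
\ord(qq'-q'q)\le\ord q+\ord q'-1.
\end{equation}
Acting on coefficients, $\lambda_j$ defines a derivation of $L(\xi)$, and a derivation of $Q$ which does not raise the order.

Let $E$ be a left $Q$-vector space of finite dimension $n\ge1$. A {\em norm} on $E$ is a function $\nu(\sum q_iv_i)=\max_i(\ord q_i+w_i)$, where $(v_i)$ is a basis, called {\em adapted}, and $w_i\in\mathbb Q$. Any two norms differ by a bounded function on $E\setminus\{0\}$.

Conversely, let $\nu':E\to\frac1h\mathbb Z\cup\{-\infty\}$ be ultrametric, at bounded distance from a norm, and satisfy $\nu'(qx)=\ord q+\nu'(x)$. Then $\nu'$ is a norm. For $e=0$ this is the existence of a basis adapted to a flag. For $e>0$, the ball $\{\nu'\le0\}$ lies between two lattices, so it is free of rank $n$ over the valuation ring $\{\ord\le0\}$. The spaces $\{\nu'\le t\}/\{\nu'<t\}$, $-1<t\le0$, then have total dimension $n$ over the residue field, and lifting bases of them gives an adapted basis.

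An additive map $T:E\to E$ has {\em order $\le\rho$} if $\nu(Tx)\le\nu(x)+\rho$ for all $x$. If $T$ is $Q$-linear and $Tv_i=\sum_kt_{ik}v_k$, this means that $\ord t_{ik}\le\rho+w_i-w_k$. Let $\bar T$ be the matrix over $L(\xi)$ whose entry is the symbol of $t_{ik}$ when equality holds, and $0$ otherwise. It represents the map induced by $T$ on the graded space of $\nu$, with scalars extended to $L(\xi)$.

Suppose that the $\lambda_j$ act on $E$ by commuting additive maps, with $\lambda_j(qx)=\lambda_j(q)x+q\lambda_jx$. Call $x\in E$ {\em slow} if there are $\rho'<1$ and $C$ such that $\nu(\lambda^\alpha x)\le\rho'|\alpha|+C$ for all multi-indices $\alpha$. This does not depend on $\nu$. The slow elements form a $Q$-subspace which is stable under the $\lambda_j$.
\end{para}

\begin{lem}\label{trace} Let $T$ be a $Q$-linear automorphism of $E$.
\begin{enumerate}
\item There is a unique $\rho\in\mathbb Q$ such that, for some norm, $T$ has order $\le\rho$ and $\bar T$ is not nilpotent. The characteristic polynomial $\chi_T\in L(\xi)[z]$ of $\bar T$ is the same for all norms in which $T$ has order $\le\rho$.
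\item If $T$ commutes with the $\lambda_j$ and all elements of $E$ are slow, then the $\lambda_j$ kill the coefficients of $\chi_T$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a basis made of chains $v_j,Tv_j,\ldots,T^{n_j-1}v_j$, such that
\[T^{n_j}v_j\equiv\sum_{i=1}^{n_j}q_{ji}T^{n_j-i}v_j\]
modulo the span of the previous chains. As $T$ is invertible, the $q_{ji}$ are not all zero. Let $\rho=\max\ord(q_{ji})/i$. Give $T^iv_j$ the weight $w_j+i\rho$, where $w_j$ increases fast enough with $j$. Then $T$ has order $\le\rho$, and $\bar T$ is block diagonal with companion blocks. At least one block is not nilpotent.

Now fix any $\rho$, and let $T$ have order $\le\rho$ for both $\nu$ and $\nu'$. Choose $h$ so that $\rho$ and all finite values of the two norms lie in $\frac1h\mathbb Z$. The norms $\max(\nu,\nu'+j/h)$, $j\in\mathbb Z$, pass from $\nu$ to a translate of $\nu'$. So to compare the characteristic polynomials we may assume that $\nu\le\nu'\le\nu+1/h$. The balls then satisfy $F_{t-1/h}\subseteq F'_t\subseteq F_t$. Up to a shift, the two graded spaces are both extensions of the $T$-modules $\bigoplus_tF_t/F'_t$ and $\bigoplus_tF'_t/F_{t-1/h}$, in opposite orders. Hence the characteristic polynomials agree. Uniqueness of $\rho$ follows, because $\bar T=0$ whenever $T$ has order strictly less than the bound used to define it.

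(2) Let $T$ have order $\le\rho$ for $\nu$. Applying slowness to an adapted basis, we find a rational $\rho'\in[0,1)$ and $C$ such that $\nu(\lambda^\alpha x)\le\nu(x)+\rho'|\alpha|+C$ for all $x$ and $\alpha$. Put
\[\nu'(x)=\max_\alpha\big(\nu(\lambda^\alpha x)-\rho'|\alpha|\big).\]
The Leibniz rule gives $\nu'(qx)\le\ord q+\nu'(x)$, and applying this to $q^{-1}$ gives equality. So $\nu'$ is a norm. For $\nu'$, the map $T$ has order $\le\rho$ and each $\lambda_j$ has order $\le\rho'$.

Take a basis $(v_i)$ adapted to $\nu'$, with weights $w_i$. Fix $r\geq 1$ and $j$, and write $T^rv_i=\sum_ks_{ik}v_k$ and $\lambda_jv_i=\sum_ka_{ik}v_k$. Comparing the diagonal entries in $\lambda_jT^r=T^r\lambda_j$ gives
\[\lambda_j\Big(\sum_is_{ii}\Big)=\sum_{i,k}(a_{ik}s_{ki}-s_{ki}a_{ik}).\]
By \eqref{comm}, each term on the right has order at most
\[(\rho'+w_i-w_k)+(r\rho+w_k-w_i)-1<r\rho.\]
Taking symbols in degree $r\rho$, we get $\lambda_j(\tr\bar T^r)=0$. We conclude by Newton's identities.
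\end{proof}

\begin{thm}\label{bilinear}
Let $W$ and $M$ be finitely generated modules, both pure of degree $d$. Assume that $W\otimes M$ has a non-zero submodule of degree $\le d$. Then $M(k)$ embeds in $W$ for some $k\in\F_d$.
\end{thm}

\begin{proof}
Take $w\ne0$ in $W\otimes M$ with $\deg Dw\le d$. Replace $M$ by a critical quotient of degree $d$ of the submodule generated by the right coefficients of $w$, and $w$ by its image. By Lemma \ref{sol}(3), $Dw$ is pure of degree $d$. Replacing $w$ by a non-zero element of $Dw$, we may assume that $N=Dw$ is critical. By Lemma \ref{sol}(3) and Remark \ref{modules}(a), $N$ embeds in $M$ and in $W$, by evaluating the other factor at a solution. By Lemma \ref{twocases}, $M$ and $N$ are pure $D_0$-modules of the same degree $e\in\{d-1,d\}$. We distinguish two cases.

\smallskip\noindent
{\em Case 1: $e=d$}. Put $R=D$. The image of $w$ under the embedding $N\to W$ is a linear combination of the left coefficients of $w$, and generates a $D_0$-module of degree $e$.

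\smallskip\noindent
{\em Case 2: $e=d-1$}. Put $R=D_0$, and repeat the reduction over $D_0$. That is, replace $M$ by a critical quotient of degree $e$ of the $D_0$-module generated by the right coefficients of $w$. Then replace $N$ by a cyclic critical submodule $D_0w$ of the $D_0$-module generated by the image of the old $w$. We do not change $W$. By Lemma \ref{twocases}, each non-zero element of $W$ generates a $D_0$-module of degree $\ge e$.

\smallskip
In both cases, $M$ and $N=Rw\subseteq W\otimes M$ are critical $R$-modules of degree $e$, and are pure of degree $e$ over $D_0$. The left coefficients of $w$ generate a $D_0$-module $W_0$ with $\deg_0W_0\ge e$.

\medskip\noindent
{\bf Claim 1}. There are $0\ne x\in M$ and a subspace $\Lambda\subseteq\U\Delta$ of codimension $e$, closed under the bracket, such that $\Ch(D_0x)=\Lambda^\perp$. In Case 1, $\Lambda$ is normalised by a positive power of $\si$.

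\smallskip
Let $S$ be a critical quotient of $W_0$ of degree $\ge e$, and let $w'\neq0$ be the image of $w$ in $S\otimes M$. Let $M'\subseteq M$ be the $D_0$-module generated by the right coefficients of $w'$. Let $V$ be a component of $\Ch(S)$ of maximal dimension, and $V_2$ a component of $\Ch(M')$. By Lemma \ref{sum}, the closure of $V+V_2$ has dimension at most $\deg_0D_0w'\le e$. It is irreducible, and contains the cones $V$ and $V_2$. As $\dim V\geq e$, it equals $V$, and $\dim V=e$.

So $\Ch(M')\subseteq V$, with equality because $\deg_0M'=e$. Taking $V_2=V$ gives $V+V=V$. Hence the cone $V$ is a linear space $\Lambda^\perp$. By purity, $\Ch(D_0x)=V$ for every non-zero $x\in M'$. Gabber's theorem \cite{Ga} says that the ideal of a characteristic variety is closed under the Poisson bracket. So $\Lambda$ is closed under the Lie bracket.

In Case 1, $\Ch(D_0\si^ix)=\si^i(V)$. Every finitely generated $D_0$-submodule of $M$ has multiplicity at most $\mu_d(M)$. So there are only finitely many spaces $\si^i(V)$, and the claim is proved.

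\medskip
In Case 1, let $k=F_\Lambda$, and let $\tau=\si^\ell$ be the least positive power of $\si$ normalising $\Lambda$. In Case 2, let $k=C_\Lambda$ and $\tau={\rm id}$. Then $k\in\F_d$.

Take the basis $(\lambda_j)$ of \eqref{basis}. The classes of $\delta_1,\ldots,\delta_e$ in $M(k)$ are linearly independent. By Lemma \ref{sol}(1) there are $y_1,\ldots,y_e\in k$ with $\det(\delta_iy_j)\ne0$. Let $\partial_1,\ldots,\partial_e$ be the basis of the span of $\delta_1,\ldots,\delta_e$ for which $(\partial_iy_j)$ is the identity matrix. The derivations $[\partial_i,\partial_j]$, $[\lambda_j,\partial_i]$ and $\tau\partial_i\tau^{-1}-\partial_i$ lie in this span and kill $y_1,\ldots,y_e$, so they vanish. Thus the $\partial_i$, the $\lambda_j$ and $\tau$ all commute.

A power of the ideal of $V$ consists of symbols of operators killing $x$. So for some $h\ge1$ and all $\alpha$ with $|\alpha|=h$ we have
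\begin{equation}\label{rel}
\lambda^\alpha x=\sum_{|\beta|<h}q_{\alpha\beta}\lambda^\beta x,\qquad q_{\alpha\beta}\in\U[\partial],\quad\ord q_{\alpha\beta}\le h-1-|\beta|.
\end{equation}

Choose $u_0\in\Sol(W)$ with $(u_0\otimes1)(w)\ne0$. Let $K$ be such that $W$, $M$, $w$, $x$, $u_0$, the $\lambda_j$, the $\partial_i$ and the $q_{\alpha\beta}$ are all defined over $K$. Let $u\in\Sol(W)$ be generic over $K$, and put $L=K\langle u\rangle$. Let $M_L$ and $N_L$ be the $L$-forms of $M$ and $N$, and let $Q$ be as in \ref{norms}. The $\lambda_j$ and $\tau$ act on
\[\widetilde M=Q\otimes_{L[\partial]}M_L\quad\text{and}\quad\widetilde N=Q\otimes_{L[\partial]}N_L.\]

A free $L[\partial]$-submodule of rank $n$ contributes $n$ to $\mu_e$. So $\widetilde M$ has finite dimension, and $R$-modules of degree $<e$ are $L[\partial]$-torsion. The maps $u\otimes1$ and $u_0\otimes1$ are non-zero $R$-linear maps $N_L\to M_L$. By criticality they are injective, with cokernels of degree $<e$. Hence they induce isomorphisms $P_u,P_{u_0}:\widetilde N\to\widetilde M$. Put $T=P_uP_{u_0}^{-1}$. It is $Q$-linear, and commutes with the $\lambda_j$ and $\tau$.

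\medskip\noindent
{\bf Claim 2}. The space $E$ of slow elements of $\widetilde M$ is non-zero.

\smallskip
No non-zero element of $L[\partial]$ kills $x$, because the symbols of the $\partial_i$ are coordinates on $V$. So $x\ne0$ in $\widetilde M$. Put $\rho'=1-1/h$, and choose $C$ so that $\nu(\lambda^\gamma x)\le\rho'|\gamma|+C$ when $|\gamma|<h$. We prove this for all $\gamma$ by induction on $|\gamma|$. Write $\gamma=\gamma'+\alpha$ with $|\alpha|=h$, and apply $\lambda^{\gamma'}$ to \eqref{rel}. The terms coming from $\beta$ have norm at most
\[h-1-|\beta|+\rho'(|\gamma'|+|\beta|)+C\le\rho'(|\gamma'|+h)+C.\]
This proves the claim.

\medskip
The maps $T^{\pm1}$ and $\tau^{\pm1}$ have finite order in any norm and commute with the $\lambda_j$, so they preserve $E$. Let $\chi=z^n+c_1z^{n-1}+\cdots+c_n$ be the polynomial which Lemma \ref{trace} attaches to $T|_E$. The $\lambda_j$ kill its coefficients. As $\tau$ is a semilinear automorphism of $E$ commuting with $T$, the uniqueness in Lemma \ref{trace}(1) shows that $\tau$ fixes them. Write $c_i$ as a quotient of coprime polynomials in $\xi$, with one coefficient of the denominator equal to $1$. Then all coefficients of these two polynomials lie in $k\cap L$.

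Since $u$ is generic, the difference-differential field $L$ has a $K$-automorphism $\varphi$ with $\varphi(u)=2u$. It acts semilinearly on $\widetilde M$, preserves $E$, and conjugates $T$ to $2T$. By uniqueness again, $\varphi(c_i)=2^ic_i$. Some $c_i$ is non-zero, and so does not belong to $K(\xi)$. We have therefore found an element $c\in(k\cap L)\setminus K$.

Its differential $\dd c$ is a non-zero element of $\Omega(u/K)\simeq W$. It is fixed by $\tau$, and killed by the $\lambda_j$, whose coefficients are in $K$. So there is a non-zero homomorphism $M(k)\to W$. It is injective by Lemma \ref{fieldcritical}.
\end{proof}

\section{Canonical bases}

\begin{para}\label{setup}
Let $a$ and $b$ be tuples with $\deg(ab/K)\le d$. Inside $\Omega=\Omega_{\U/K}$, put
\[X=\Omega(a/K),\qquad Y=\Omega(b/K),\qquad I=X\cap Y.\]
Thus $X/I=\Omega(a/Kb)$ and $Y/I=\Omega(b/Ka)$. Let $J/I$ and $J'/I$ be the largest submodules of degree $<d$ of $X/I$ and of $Y/I$. Each of $X/J$ and $Y/J'$ is zero or pure of degree $d$.

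Let $(x_i)$ be a transcendence basis of $K\langle a\rangle$ over $K$, so that $(\dd x_i)$ is a basis of $X$. Choose a set $\Sigma$ of indices such that $(\dd x_j)_{j\in\Sigma}$ gives a basis of $X/J$. Then $J$ has a unique basis of the form
\[\alpha_i=\dd x_i-\sum_{j\in\Sigma}c_{ij}\,\dd x_j\qquad(i\notin\Sigma).\]
We call the $c_{ij}$ the {\em coordinates} of $J$. Every automorphism of $\U$ over $Kab$ preserves $J$, so they lie in $\dcl(Kab)$.

The exterior derivative sends $X$ into $\Omega\wedge X$. Consider the composite
\[\theta:J\xrightarrow{\ \dd\ }\Omega\wedge X\longrightarrow(\Omega/X)\otimes X\longrightarrow(\Omega/X)\otimes(X/J).\]
It is $\U$-linear, because $\dd(f\alpha)=\dd f\wedge\alpha+f\,\dd\alpha$ and the first term dies when $\alpha\in J$. It commutes with $\Delta$ and $\si$, so it is $D$-linear. We have
\begin{equation}\label{theta}
\theta(\alpha_i)=-\sum_{j\in\Sigma}\dd c_{ij}\otimes\dd x_j.
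\end{equation}
So $\theta$ takes its values in $(Y/I)\otimes(X/J)$, and vanishes exactly when all coordinates of $J$ are in $\acl(Ka)$. Exchanging $a$ and $b$, we get coordinates of $J'$ and a map $\theta':J'\to(X/I)\otimes(Y/J')$.
\end{para}

\begin{lem}\label{curvature} In the situation of \ref{setup}, assume that
\begin{enumerate}
\item[(i)] every element of $\acl(Kab)$ of degree $<d$ over $Kb$ lies in $\acl(Kb)$;
\item[(ii)] $b$ is algebraic over $K$ and a Morley sequence $a_1,\ldots,a_n$ in $\tp(a/\acl(Kb))$.
\end{enumerate}
If $\theta=0$, then $\deg(b/Ka)<d$.
\end{lem}

\begin{proof}
Let $\alpha\in I$. Using a basis of $\Omega$ which contains bases of $I$, $X$ and $Y$, we see that
\[\dd\alpha\in(\Omega\wedge X)\cap(\Omega\wedge Y)=\Omega\wedge I+Y\wedge X.\]
Write $\dd\alpha\equiv\sum\eta_l\wedge\zeta_l$ modulo $\Omega\wedge I$, with $\eta_l\in Y$ and $\zeta_l\in X$. Then $\theta(\alpha)$ is the class of $\sum\eta_l\otimes\zeta_l$, and $\theta'(\alpha)$ is the class of $-\sum\zeta_l\otimes\eta_l$. As $\theta=0$, the map
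\[J'\longrightarrow(X/J)\otimes(Y/J')\]
induced by $\theta'$ vanishes on $I$. Its image thus has degree $<d$, and is zero by Lemma \ref{sol}(3). By \eqref{theta} for $\theta'$, the differentials of the coordinates of $J'$ lie in $J/I$. So these coordinates have degree $<d$ over $Kb$, and by (i) they belong to $\acl(Kb)$.

Hence $J'$ is preserved by all automorphisms over $\acl(Kb)$. Put $X_i=\Omega(a_i/K)$. Then $X_i\cap Y$ is conjugate to $I$ over $\acl(Kb)$, so it is contained in $J'$. The $a_i$ are independent over $Kb$, so the images of the $X_i$ in $\Omega/Y$ are linearly independent subspaces. By (ii), $Y\subseteq\sum X_i$. It follows that $Y=\sum(X_i\cap Y)\subseteq J'$, which means that $\deg Y/I<d$.
\end{proof}

\begin{lem}\label{coordinates}
Each coordinate of $J$ lies in $K\langle a,t_1,\ldots,t_n\rangle$ for some $t_1,\ldots,t_n\in\Sol(X)$.
\end{lem}

\begin{proof}
The module $X$ is defined over $K\langle a\rangle$, and we identify $t\in\Sol(X)$ with $t(\dd a)$. Fix $i\notin\Sigma$. If $t$ vanishes on $J$, then $t(\dd x_i)=\sum_jc_{ij}t(\dd x_j)$, where $j$ runs over a fixed finite subset of $\Sigma$. The values $t(\dd x_i)$ and $t(\dd x_j)$ lie in $K\langle a,t\rangle$. Such $t$ separate the points of $X/J$, so finitely many of these linear equations determine the $c_{ij}$.
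\end{proof}

\begin{lem}\label{transfer}
Let $\tp(c/A)$ be foreign to $\F_d$ and to degree $<d$. Assume that every critical submodule of $\Omega(c/A)$ of degree $d$ has a non-zero submodule which embeds in some $M(k)$, $k\in\F_d$. Then $\tp(c/A)$ is foreign to $\Sol(Z)$ for every finitely generated module $Z$ of degree $\le d$.
\end{lem}

\begin{proof}
We use induction on the length of a chain in $Z$ as in Remark \ref{modules}(c). Let $Z$ be defined over $B\supseteq A$, with $c\ind_AB$, and let $t\in\Sol(Z)$. We must show that $c\ind_Bt$. We may enlarge $B$ by parameters independent from $ct$ over $B$. After moving the chain by an automorphism over $B$, we may therefore assume that it is defined over $B$. Let $Z'$ be its last proper term, and $S=Z/Z'$.

By induction $c\ind_Bt|_{Z'}$, so we may add $t|_{Z'}$ to $B$. We may then also add a conjugate $t'$ of $t$ over $B$ which is independent from $ct$ over $B$. It remains to show that $c\ind_Bg$, where $g=t-t'\in\Sol(S)$.

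If $\deg(g/B)<d$, this follows from foreignness. Otherwise $S$ is critical of degree $d$, and $\Omega(g/B)\simeq S$. If $\Omega(g/B)\cap\Omega(c/B)=0$ we are done. If not, then since $\Omega(c/B)\simeq\Omega(c/A)$, some non-zero submodule $S'\subseteq S$ embeds in $M(k)$, with $k\in\F_d$. As above, we may assume that $S'$, $k$ and the embedding are defined over $B$.

By Lemma \ref{sol}(2), $g|_{S'}$ extends to a solution of $M(k)$, that is, to an element $y\in k$. The module $\Omega(g/By)$ is a quotient of $S/S'$, so $\deg(g/By)<d$. The two foreignness assumptions give first $c\ind_By$, and then $c\ind_{By}g$. Hence $c\ind_Bg$.
\end{proof}

\begin{thm}\label{main}
Let $B\supseteq K$ be an algebraically closed difference-differential subfield of $\U$, possibly large, and let $\deg(a/K)\le d$. Assume that every element of $\acl(Ba)$ of degree $<d$ over $B$ lies in $B$. Let $b$ generate $\Cb(a/B)$. Then $\tp(b/Ka)$ is analysable in $\F_d$ and the types of degree $<d$.
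\end{thm}

\begin{proof}
Condition (ii) of Lemma \ref{curvature} holds, and it implies that $\deg(ab/K)\le d$. Condition (i) holds as well: an element of $\acl(Kab)$ of degree $<d$ over $Kb$ lies in $B$, and is independent from $B$ over $Kb$.

Apply Lemma \ref{notforeign} repeatedly, starting from $A=Ka$ and adding the new element to $A$ each time. The SU-rank of $b$ drops at every step, so the process stops. We obtain $c_1,\ldots,c_r\in\acl(Kab)$ as in the definition of analysability, except that in place of $b\in\acl(Kac_1\ldots c_r)$ we know that $\tp(b/Kac_1\ldots c_r)$ is foreign to $\F_d$ and to degree $<d$. Replacing $a$ by $ac_1\ldots c_r$ preserves (i), (ii) and the bound on the degree. So we assume that $\tp(b/Ka)$ is foreign to both, and we must show that $b\in\acl(Ka)$.

Suppose not. By foreignness, $\deg(b/Ka)=d$. So $\theta\ne0$ by Lemma \ref{curvature}, and $M=X/J$ is pure of degree $d$. Let $W\ne0$ be the submodule of $Y/I$ generated by the $\dd c_{ij}$. By Noetherianity, $W=\Omega(c/Ka)$ for a finite tuple $c$ of coordinates of $J$. The type $\tp(c/Ka)$ is also foreign to $\F_d$ and to degree $<d$.

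\medskip\noindent
{\bf Claim}. Every critical submodule $S\subseteq W$ of degree $d$ has a non-zero submodule which embeds in some $M(k)$, $k\in\F_d$.

\smallskip
Let $W'\subseteq W$ be a submodule maximal with $W'\cap S=0$. Every non-zero submodule of $W/W'$ meets $S$, so $W/W'$ is pure of degree $d$. By \eqref{theta}, $\theta(J)\subseteq W\otimes M$, and its image in $(W/W')\otimes M$ is non-zero. This image has degree at most $\deg J\le d$. By Theorem \ref{bilinear}, $W/W'$ contains a copy of some $M(k)$, and this copy meets $S$. The claim is proved.

\medskip
By Lemma \ref{transfer}, $\tp(c/Ka)$ is foreign to $\Sol(X)$. Adding solutions one at a time, we see that $c$ is independent over $Ka$ from every tuple of elements of $\Sol(X)$. By Lemma \ref{coordinates}, $c\in\acl(Ka)$. This contradicts $W\ne0$.
\end{proof}

\section{Regular types and definable groups}

Recall that a non-algebraic type is {\em regular} if it is orthogonal to all its forking extensions. Let $p$ be a regular type over $K$. For $A\supseteq K$, the {\em $p$-closure} $\cl_p(A)$ is the set of elements whose type over $A$ is hereditarily orthogonal to $p$. We use the following standard properties (\cite{W1}, \S3.5, and \cite{W2}):
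\begin{itemize}
\item $\cl_p(A)$ is algebraically closed, and $\cl_p(Ac)=\cl_p(A)$ for $c\in\cl_p(A)$;
\item if $A\subseteq B$, $c\in\cl_p(B)$ and $c\ind_AB$, then $c\in\cl_p(A)$.
\end{itemize}

\begin{defn}
The type $p$ is {\em locally modular} if $\Cb(a/\cl_p(A))\subseteq\cl_p(Ka)$ for every tuple $a$ of realisations of $p$ and every $A\supseteq K$. Equivalently, $a$ is independent from $\cl_p(A)$ over $\cl_p(Ka)\cap\cl_p(A)$.
\end{defn}

\begin{thm}\label{dichotomy}
Let $p$ be a regular type of $\dcfa$, and let $d$ be the least degree of a type non-orthogonal to $p$. Then $p$ is locally modular, or $p$ is non-orthogonal to a generic type of a field in $\F_d$.
\end{thm}

\begin{proof}
Let $p$ be over $K$, and assume that it is orthogonal to the generic types of all fields in $\F_d$. By the choice of $d$, it is foreign to degree $<d$. Non-generic elements of these fields have degree $<d$, so $p$ is foreign to $\F_d$. The two properties of $\cl_p$ then show that $c\in\cl_p(A)$ whenever $\tp(c/A)$ is analysable in $\F_d$ and the types of degree $<d$.

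If $y$ realises $p$, Lemma \ref{notforeign} gives $y^0\in\acl(Ky)\setminus K$ with $\deg(y^0/K)\le d$. The type $\tp(y/Ky^0)$ forks over $K$, so $y\in\cl_p(Ky^0)$ by regularity. Hence for a tuple $a$ of realisations of $p$ there is a tuple $a^0$ from $\acl(Ka)$ with $\deg(a^0/K)\le d$ and $a\in\cl_p(Ka^0)$.

Let $B=\cl_p(A)$, with $A\supseteq K$. It contains every element of degree $<d$ over it. Let $b$ generate $\Cb(a^0/B)$. By Theorem \ref{main}, $b\in\cl_p(Ka^0)\subseteq\cl_p(Ka)$.

Now let $z\in\Cb(a/B)$. Choose a small algebraically closed $B'\subseteq B$ containing $K$, $b$ and $\Cb(a/B)$. Then $z$ is algebraic over a Morley sequence $(a_ia_i^0)$ in $\tp(aa^0/B')$. So $z$ lies in the $p$-closure of $Kb$ together with the $a_i^0$. The sequence $(a_i^0)$ is independent from $B'$ over $Kb$. Therefore $z\in\cl_p(Kb)\subseteq\cl_p(Ka)$.
\end{proof}

The dichotomy lets us prove local modularity of a non-linear equation by looking only at its linearisation.

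\begin{cor}\label{test}
Assume that $\Omega(a/K)$ is critical of degree $d$. Then $\tp(a/K)$ is regular. It is locally modular unless some non-zero submodule of $\Omega(a/K)$ embeds in $M(k)$ for a field $k\in\F_d$.
\end{cor}

\begin{proof}
The module of a forking extension is a proper quotient of $\Omega(a/K)$, so it has degree $<d$. If $a\ind_KB$ and $a$ forks with $y$ over $B$, then $\Omega(a/K)$ and $\Omega(y/B)$ have a common non-zero submodule. By purity, $\deg(y/B)\ge d$. This proves regularity. For the second assertion, apply Theorem \ref{dichotomy} and take $y$ generic in the field.
\end{proof}

In particular, the generic types of the fields in $\F_d$ are regular.

\begin{ex}
Let $m=1$, and consider an equation $\delta y=F(\si^{-r}y,\ldots,\si^sy)$, where $F$ is a rational function over $K$ which depends on some $\si^iy$ with $i\ne0$. Examples are $\delta y=\si y$ and the Volterra lattice $\delta y=y(\si y-\si^{-1}y)$. Let $a$ be a solution for which the $\si^ia$ are algebraically independent over $K$. We claim that $\tp(a/K)$ is regular and locally modular.

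The module $\Omega(a/K)$ has basis $(\si^i\dd a)_{i\in\mathbb Z}$. Its non-zero submodules have finite codimension, so it is critical of degree $1$. On a non-zero element, $\si$ raises the largest index that occurs, and $\delta$ raises the largest or lowers the smallest. So no non-zero element lies in a finite-dimensional subspace stable under $\si$, or in one stable under $\delta$. But $\F_1$ consists of $\fix(\si)$ and the field of constants. Every element of the first module $M(k)$ lies in such a subspace for $\si$, and every element of the second in such a subspace for $\delta$. Corollary \ref{test} applies.
\end{ex}

We return to groups. Up to finite index and finite kernel, every definable group is a Zariski dense subgroup of a connected algebraic group, and its generic types are Zariski generic in that group (\cite{BCM}, \S2.2). The main theorem of \cite{BCM} finds a field when the algebraic group is simple. Here we find one whenever it is non-commutative, provided that the generic type has no part of lower degree.

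\begin{cor}\label{groups}
Let $H$ be a connected non-commutative algebraic group over $K$, and $G\le H(\U)$ a Zariski dense $K$-definable subgroup. Let $g$ be generic in $G$ over $K$, and $d=\deg(g/K)$. Assume that every element of $\acl(Kg)$ of degree $<d$ over $K$ lies in $K$. Then $\tp(g/K)$ is non-orthogonal to a generic type of a field in $\F_d$.
\end{cor}

\begin{proof}
By Lemma \ref{notforeign}, $\tp(g/K)$ is foreign to degree $<d$. Suppose that the conclusion fails, so that it is also foreign to $\F_d$. Let $g,g',h$ be independent realisations of this type. Put $B=\acl(Kgg')$ and $a=(h,g'ghg^{-1})$. Then $\deg(a/K)\le d$, and $g\ind_Ka$ because $g'$ is generic over $Kgh$. As $\acl(Ba)=\acl(Bh)$ and $\tp(h/B)$ is foreign to degree $<d$, Theorem \ref{main} applies.

The Zariski locus of $a$ over $B$ is the graph of the map $y\mapsto g'gyg^{-1}$ on $H$. This graph is defined over $\Cb(a/B)$, and it determines the image $\bar g$ of $g$ in $H/Z(H)$. So $\bar g$ is algebraic over $K\Cb(a/B)$. Now $\tp(\bar g/Ka)$ is foreign to $\F_d$ and to degree $<d$, so $\bar g$ is independent from each successive step of the analysis given by Theorem \ref{main}. Hence $\bar g\in\acl(Ka)$, and so $\bar g$ is $K$-rational. Since $\bar g$ is Zariski generic in $H/Z(H)$, the group $H$ is commutative, a contradiction.
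\end{proof}

\begin{rem}
\begin{enumerate}
\item[(a)] For $d=0$, the canonical base property of \cite{LS1} gives almost internality in Theorem \ref{main}. For $d>0$ we have proved only analysability, and we leave open whether the analysis can always be shortened to one internal step followed by one step of degree $<d$.
\item[(b)] The automorphism enters through the two cases of Theorem \ref{bilinear}, which produce the two kinds of fields. If it is left out, one argues as in Case 2 with $e=d$, and the proofs apply to $\dcf$.
\end{enumerate}
\end{rem}

\end{document}
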